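# The Cohen–Macaulay property for fixed-type loci in the moduli space of Langlands parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a non-archimedean local field of residue characteristic $p$ and let $l\ne p$. We prove that the framed deformation rings of an $n$-dimensional mod $l$ Galois representation of $F$ with fixed semisimplified restriction to inertia are Cohen–Macaulay. There is no condition on $n$, $l$, $F$ or the residual representation. This answers a question of Shotton. The same holds for any union of types, and the rings of supercuspidal type are Gorenstein. The proof patches cusp forms over a global function field, where Whittaker expansions give multiplicity one modulo $l$.

## 1. Introduction and overview

Let $F$ be a non-archimedean local field of residue characteristic $p$, with absolute Galois group $G_F$ and inertia group $I_F$. Fix a prime $l\neq p$ and a sufficiently large finite extension $L/\mathbb Q_l$, with ring of integers $\mathcal O$, uniformiser $\lambda$ and residue field $\mathbb F$.

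The parameters in the local Langlands correspondence for $\mathrm{GL}_n(F)$ vary in a moduli scheme $\mathrm{Loc}^\square_n$ over $\mathcal O$. Its completed local ring at $\bar\rho:G_F\to \mathrm{GL}_n(\mathbb F)$ is the universal lifting ring $R_{\bar\rho}$. This is a reduced, $\mathcal O$-flat complete intersection of dimension $n^2+1$ [Hel20, Sho18, DHKM25]. The Taylor–Wiles–Kisin method mostly uses quotients of $R_{\bar\rho}$ on which the action of inertia is prescribed.

**Definition 1.1.** The *type* of a characteristic zero lift $\rho$ of $\bar\rho$ is the isomorphism class of $(\rho|_{I_F})^{\rm ss}$. Only finitely many types occur, and the type is locally constant on $\operatorname{Spec}R_{\bar\rho}[1/l]$. A set $\mathcal T$ of types therefore determines an idempotent $\varepsilon_{\mathcal T}\in R_{\bar\rho}[1/l]$. We put
$$J_{\mathcal T}=\{f\in R_{\bar\rho}: f\varepsilon_{\mathcal T}=0\},\qquad R_{\bar\rho,\mathcal T}=R_{\bar\rho}/J_{\mathcal T}.$$
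Thus $\operatorname{Spec}R_{\bar\rho,\mathcal T}$ is the Zariski closure of the lifts with type in $\mathcal T$. We write $R_{\bar\rho,\tau}$ when $\mathcal T=\{\tau\}$.

For banal $l$, different types never meet, and the interesting geometry lies in the individual irreducible components. Under a closely related hypothesis, Funck [Fun26] determined the smooth unipotent components for all split groups and applied this to Hida families.

For general $l$, the types meet in the special fibre, and no general equations for $R_{\bar\rho,\tau}$ are known. Shotton computed these rings for $n=2$ and found them to be Cohen–Macaulay ([Sho16] and the appendix to [HP19]). In [Sho16] he asked whether this holds for every $n$. We prove that it does.

**Theorem 1.2.** *Let $n\geq1$, $l\ne p$ and $\bar\rho:G_F\to\mathrm{GL}_n(\mathbb F)$ be arbitrary.*

1. *For every set of types $\mathcal T$, the ring $R_{\bar\rho,\mathcal T}$ is zero or Cohen–Macaulay of dimension $n^2+1$.*
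2. *If $\mathcal T_1\cap\dots\cap\mathcal T_c=\emptyset$, then $R_{\bar\rho}/(J_{\mathcal T_1}+\dots+J_{\mathcal T_c})$ is zero or Cohen–Macaulay of dimension $n^2$.*
3. *If $\tau$ is the type of an absolutely irreducible lift, then $R_{\bar\rho,\tau}$ is Gorenstein.*

The primes $l\le n$, including $l=2$, are allowed, and the rings are not normalised.

One cannot in general fix the conjugacy class of the monodromy operator as well. For example, suppose that the residue cardinality $q$ has order greater than $3$ modulo $l$, and that $\bar\rho$ is unramified with Frobenius eigenvalues $1,q,q^2$. Then $R_{\bar\rho}$ is a power series ring over $\mathcal O[[x_1,y_1,x_2,y_2]]/(x_1y_1,x_2y_2)$. The closure of the locus with rank one monodromy is $\{x_1=y_2=0\}\cup\{x_2=y_1=0\}$, which is not Cohen–Macaulay.

As in [Sno18, HP19], the Cohen–Macaulay property removes torsion from global deformation rings.

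**Corollary 1.3.** *Let $B$ be a completed tensor product over $\mathcal O$ of rings $R_{\bar\rho,\mathcal T}$ and of $\mathcal O$-flat Cohen–Macaulay complete local rings with residue field $\mathbb F$. Let $\Lambda$ be $\mathcal O$ or a power series ring over it. Suppose that $R=B/(f_1,\dots,f_c)$ is a finite $\Lambda$-algebra, with $c\le\dim B-\dim\Lambda$. Then $R$ is free over $\Lambda$. In particular, a surjection $R\to\mathbb T$ which is an isomorphism after inverting $l$ is an isomorphism.*

Odd polarised global deformation rings have presentations with this number of relations over their local rings [CHT08, BG19]. Automorphy lifting theorems supply finiteness and $R[1/l]=\mathbb T[1/l]$ in many cases [BLGGT14, All16]. When the rings above $l$ are Cohen–Macaulay, as in the Fontaine–Laffaille case, such a theorem becomes an integral $R=\mathbb T$ theorem with arbitrary types away from $l$.

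For $n>2$, Funck's thesis [Fun23] treats certain unions of unipotent components. Funck and Shotton [FS24] treat the Steinberg component for $n=3<l$ and $q\equiv1\pmod l$.

The closest result is that of Sempliner and Yang [SY26]. Using Zhu's categorical correspondence [Zhu25], they obtain an exact functor from unipotent $\overline{\mathbb F}_l$-representations of a finite reductive group to maximal Cohen–Macaulay sheaves. Their general theorem assumes expected statements in local geometric Langlands. Their unconditional application to the unipotent locus in the special fibre takes $l\mid q-1$ and $l$ larger than the Coxeter number. We construct a substitute for their functor over $\mathcal O$, for $\mathrm{GL}_n$ and every $l$, by global means.

The method is as follows. Patching gives an exact functor $M$ from lattices in representations of $\mathrm{GL}_n(\mathbb F_q)$ to maximal Cohen–Macaulay modules, as in [Sho18]. If such a module is cyclic and faithful over a ring, that ring is Cohen–Macaulay; Hu and Paškūnas [HP19] use this principle when $l=p$. The work of Emerton and Helm [EH14, Hel20] suggests that the Gelfand–Graev representation should give a cyclic module. Over number fields, this is tied to the Ihara lemma conjectured in [CHT08].

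The local ring, however, does not depend on the characteristic of $F$ after reduction to the tame case. We may therefore patch over a function field, as in [BHKT19]. There, cusp forms modulo $l$ have Whittaker expansions, and cyclicity follows from an elementary calculation.

Section 2 reduces Theorem 1.2 to unramified semisimple residual representations. Section 3 contains the local calculation with Whittaker functions. Section 4 constructs the global field and proves multiplicity one. In Section 5 we patch, prove that the patched module has full support, and deduce the results above.

## 2. Types and the relation to tame parameters

For a power $q$ of $p$, consider the $\mathcal O$-scheme
$$\mathcal M_{n,q}=\{(\Phi,\Sigma)\in\mathrm{GL}_n\times\mathrm{GL}_n:\Phi\Sigma\Phi^{-1}=\Sigma^q\}.$$
It is a reduced flat local complete intersection of relative dimension $n^2$ [DHKM25, §2]. Products of these schemes are again reduced flat local complete intersections, and so are their completed local rings, by excellence.

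Let $T_q=\mathbb Z_l\rtimes\widehat{\mathbb Z}$, where $1\in\widehat{\mathbb Z}$ acts by $q$. If $\bar\Sigma$ is unipotent, the completed local ring at $(\bar\Phi,\bar\Sigma)$ is the lifting ring of a representation of $T_q$. If $\bar\Sigma=1$, it is also the lifting ring of an unramified representation of any local field with residue field $\mathbb F_q$.

The formation of $J_{\mathcal T}$ commutes with flat base change. We may therefore enlarge $L$ whenever convenient. We assume $\mu_p\subset\mathcal O$ and fix an isomorphism $\bar L\cong\mathbb C$.

Choose positive integers $n_1,\dots,n_s$, powers $q_1,\dots,q_s$ of $p$, and diagonal matrices $\bar\Phi_i\in\mathrm{GL}_{n_i}(\mathbb F)$. Let $R_0$ be the completed local ring of $\mathcal M=\prod_i\mathcal M_{n_i,q_i}$ at $((\bar\Phi_i,1))_i$. A type for $R_0$ is a tuple of types, one for each factor. We define $\varepsilon_{\mathcal T}$ and $J_{\mathcal T}\subset R_0$ as before.

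**Proposition 2.1.** *It suffices to prove Theorem 1.2 for the rings $R_0$, with $\sum n_i^2$ in place of $n^2$, and with $s=1$ in part 3.*

*Proof.* Let $P$ be the kernel of a surjection $I_F\to\mathbb Z_l$. Let $\bar\vartheta_1,\dots,\bar\vartheta_s$ represent the $G_F$-conjugacy classes of irreducible constituents of $\bar\rho|_P$, and let $G_i$ be the stabiliser of $\bar\vartheta_i$. Then $G_i/P\cong T_{q_i}$ for some $q_i$, and the lift of $\bar\vartheta_i$ to $\mathcal O$ extends to a representation $\vartheta_i$ of $G_i$. The assignments
$$\rho\mapsto(\operatorname{Hom}_P(\vartheta_i,\rho))_i,\qquad(\rho_i)_i\mapsto\bigoplus_i\operatorname{Ind}_{G_i}^{G_F}(\vartheta_i\otimes\rho_i)$$
are inverse bijections on deformations. This is [CHT08, §2.4.4]; see also [Sho18, §2]. The argument uses only the structure of $G_F/P$ and the fact that $P$ has order prime to $l$, so it applies to every $F$ and every $l\neq p$.

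Thus $R_{\bar\rho}$ is a power series ring over a completed local ring of $\mathcal M$. The type of $\rho$ determines, and is determined by, the types of the $\rho_i$. If $\rho$ is irreducible, then $s=1$ and $\rho_1$ is irreducible.

The ideals $J_{\mathcal T}$ come from conjugation-invariant ideal sheaves on $\mathcal M$. Each assertion of the theorem holds on an open invariant subset of $\mathcal M$, where points outside the subscheme concerned count as satisfying it. The orbit closure of a representation contains its semisimplification. A semisimple representation of $T_q$ in characteristic $l$ is trivial on the normal subgroup $\mathbb Z_l$. After enlarging $\mathbb F$, it is conjugate to $(\bar\Phi,1)$ with $\bar\Phi$ diagonal. ∎

### 2.1. The Gelfand–Graev lattices

The Gelfand–Graev representation of $\mathrm{GL}_n(\mathbb F_q)$ is induced from a nondegenerate character of the upper unitriangular subgroup. It is defined over $\mathcal O$. We use three standard facts, for which see [Vig96, Chapter III] and [SZ99].

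* **(G1)** Over $L$, it is a direct sum of pairwise non-isomorphic absolutely irreducible representations $\sigma_\tau$, indexed by all tame $n$-dimensional types.
* **(G2)** Let $\pi$ be an irreducible generic representation of $\mathrm{GL}_n$ over a local field with residue field $\mathbb F_q$, whose parameter has tame type $\tau$. Write $\pi^{(1)}$ for its invariants under the first principal congruence subgroup. Then $\sigma_{\tau'}$ occurs in $\pi^{(1)}$ if and only if $\tau'=\tau$.
* **(G3)** If $\tau$ is the type of an irreducible parameter, then $\sigma_\tau$ is cuspidal and remains irreducible modulo $\lambda$.

Put $\mathsf G=\prod_i\mathrm{GL}_{n_i}(\mathbb F_{q_i})$, and let $\Gamma$ be the tensor product over $\mathcal O$ of the Gelfand–Graev representations of the factors. For a set of types $\mathcal T$, define
$$0\to\Gamma^{\mathcal T}\to\Gamma\to\Gamma_{\mathcal T}\to0\tag{1}$$
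by taking $\Gamma_{\mathcal T}$ to be the image of $\Gamma$ in $\bigoplus_{\tau\in\mathcal T}\sigma_\tau$.

## 3. Uniqueness results for Whittaker functions

In this section $E$ is a local field of characteristic $p$, with integers $\mathfrak o$, maximal ideal $\mathfrak p=(\varpi)$ and residue field $k$ of order $q$. Let $U\subset\mathrm{GL}_m$ be the upper unitriangular subgroup. We embed $\mathrm{GL}_j$ in the upper left corner of $\mathrm{GL}_m$. The mirabolic subgroup $P_j\subset\mathrm{GL}_j$ consists of the matrices with last row $e_j=(0,\dots,0,1)$.

Write $m=b+n$ with $b,n\ge1$. Let $V$ be the unipotent radical of the standard parabolic subgroup of type $(1^b,n)$. Let $\mathcal K_n\subset\mathcal I$ be the inverse images of $V(k)\subset U(k)$ in $\mathrm{GL}_m(\mathfrak o)$. Put
$$D=\{\operatorname{diag}(t_1,\dots,t_b,1_n)\},\qquad D^+=\{t\in D:|t_1|\le\dots\le|t_b|\le1\}.$$
On $\mathcal K_n$-invariant vectors we have an action of $\mathrm{GL}_n(k)$, and the operators
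$$A_t=\sum_{u\in V(\mathfrak o)/tV(\mathfrak o)t^{-1}}ut\qquad(t\in D^+).$$
These commute with $\mathrm{GL}_n(k)$ and satisfy $A_tA_{t'}=A_{tt'}$.

Call a character $\theta(u)=\prod_i\psi_i(u_{i,i+1})$ of $U(E)$ *$n$-adapted* if the largest fractional ideal killed by $\psi_i$ is $\mathfrak o$ for $i\le b$ and $\mathfrak p$ for $i>b$. It then induces a nondegenerate character of the unitriangular subgroup $U(k)/V(k)$ of $\mathrm{GL}_n(k)$, and hence a character of $\mathcal I$, also denoted $\theta$.

A *Whittaker function* is a function $W:\mathrm{GL}_m(E)\to\mathbb F$ with $W(ug)=\theta(u)W(g)$ for $u\in U(E)$. Operators act on it by right translation.

**Lemma 3.1.** *Suppose that $\theta$ is $1$-adapted. Let $W$ be a Whittaker function which is invariant under $E^\times\mathrm{GL}_m(\mathfrak o)$ and is an eigenvector for the spherical Hecke operators $T_i$. If $W(1)=0$, then $W=0$.*

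*Proof.* This is Shintani's recursion [Shi76]. The value $W(\varpi^\mu)$ vanishes unless $\mu$ is dominant. For dominant $\mu$,
$$(T_iW)(\varpi^\mu)=\sum_{|I|=i}q^{c(I)}W(\varpi^{\mu+\mathbf 1_I})$$
with integers $c(I)$. The highest term has $I=\{1,\dots,i\}$, and its coefficient is invertible in $\mathbb F$. Induction on the height of $\mu$ modulo the centre shows that all these values vanish. Now use the Iwasawa decomposition. ∎

The next result requires no Hecke operators for the factor $\mathrm{GL}_n$. Its last step is a version of Gelfand's calculation of the support of a Bessel function on the mirabolic subgroup; compare [PS08].

**Proposition 3.2.** *Suppose that $\theta$ is $n$-adapted. Let $W$ be a Whittaker function with $W(g\kappa)=\theta(\kappa)W(g)$ for $\kappa\in\mathcal I$. Assume that $A_tW\in\mathbb F^\times W$ for every $t\in D^+$. If $W(1)=0$, then $W$ vanishes on $P_m(E)$.*

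*Proof.* Write $u_i(x)$ for the elementary matrix with entry $x$ in position $(i,i+1)$.

**Step 1: $W$ vanishes on $D$.** For $t\in D^+$ we have
$$(A_tW)(1)=[V(\mathfrak o):tV(\mathfrak o)t^{-1}]\,W(t).$$
The index is a power of $p$, so $W(t)=0$. If $t\notin D^+$, then $|t_i/t_{i+1}|>1$ for some $i\le b$, where $t_{b+1}=1$. For all $x\in\mathfrak o$ we have
$$W(t)=W(tu_i(x))=\psi_i(xt_i/t_{i+1})W(t),$$
so again $W(t)=0$.

**Step 2: $W$ vanishes on $\mathrm{GL}_b(E)$.** We show by induction that it vanishes on $\mathrm{GL}_j(E)D$ for $1\le j\le b$. The case $j=1$ is Step 1.

Let $j\geq2$ and $y=\operatorname{diag}(g,t',1_n)$, with $g\in\mathrm{GL}_j(E)$ and $t'$ diagonal. Take $t=\operatorname{diag}(\varpi^N1_{j-1},1_{m-j+1})$. Each coset representative in $A_t$ can be written $u''u'$, where $u'\in U(\mathfrak o)$ has off-diagonal entries only in column $j$, and $u''$ has them only in the first $j-1$ rows and the last $m-j$ columns. Since $yu''y^{-1}\in U(E)$, the eigenvalue equation expresses $W(y)$ as a linear combination of the values $W(yu't)$. We show that all of these vanish for large $N$.

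Write $yu't=\operatorname{diag}(g',t',1_n)$. The last row of $g'$ is $(\varpi^Nr,z)$, where $r$ consists of the first $j-1$ entries of the last row of $g$. If $|z|>\|\varpi^Nr\|$, row and column operations give
$$g'\in U(E)\cdot\operatorname{diag}(\mathrm{GL}_{j-1}(E),z)\cdot\mathcal I,$$
with all three factors in $\mathrm{GL}_j(E)$. The value then vanishes by induction.

Otherwise write $g'=u\operatorname{diag}(a_1,\dots,a_j)\kappa$, with $u$ upper unitriangular and $\kappa\in\mathrm{GL}_j(\mathfrak o)$. Then $|a_j|=q^{-N}\|r\|$. For $x\in\mathfrak p$ and $i<j$, the element $\kappa^{-1}u_i(x)\kappa$ fixes $W$. So $W(yu't)\ne0$ forces $|a_i|\le q|a_{i+1}|$ for all $i<j$, and hence
$$q^{-N(j-1)}|\det g|=|\det g'|\le q^{j(j-1)/2}\,q^{-Nj}\|r\|^j.$$
This is impossible for large $N$, independently of $u'$.

**Step 3: $W$ vanishes on $P_m(E)$.** Since $P_{j+1}\subset U\cdot\mathrm{GL}_j$, Step 2 gives vanishing on $P_{b+1}(E)$. Suppose that $W$ vanishes on $P_j(E)$, where $b<j<m$, and that $W(g)\neq0$ for some $g\in\mathrm{GL}_j(E)$.

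Translate on the right by the unipotent matrix having $x\in\mathfrak o^j$ in column $j+1$. The two equivariance properties give $\psi_j(e_jgx)=\psi_j(e_jx)$ for all $x$. Hence $e_jg\equiv e_j\pmod{\mathfrak p}$, so $g\in P_j(E)\mathcal I$. This is a contradiction. Thus $W$ vanishes on $P_{j+1}(E)$, and we conclude by induction. ∎

## 4. Automorphic forms over function fields

### 4.1. The global field

Fix data $(n_i,q_i,\bar\Phi_i)$ as in Section 2. Choose an odd integer $m$, prime to $l$, with $m\ge n_i+2$ for all $i$. Let $C$ be the diagonal subgroup of $\mathrm{SL}_m(\mathbb F)$, let $c$ be the permutation matrix of an $m$-cycle, and put
$$H=C\rtimes\langle c\rangle\subset\mathrm{SL}_m(\mathbb F).$$
Enlarge $\mathbb F$ so that the following hold:

* $\mu_m\subset\mathbb F$, and $C$ contains an element with distinct entries;
* the roots of $\mathrm{SL}_m$ restrict to distinct nontrivial characters of $C$;
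* for each $i$ there is $h_i=\operatorname{diag}(\alpha_{i,1},\dots,\alpha_{i,m-n_i},\bar\Phi_i)\in C$ in which the ratio of each $\alpha_{i,j}$ to any other diagonal entry lies outside $\mathbb F_l^\times$.

The last condition excludes finitely many proper closed subsets of an irreducible variety of dimension $m-n_i-1\geq1$, so it can be met. The group $H$ is absolutely irreducible and has order prime to $l$. In particular it lifts to $\mathrm{SL}_m(\mathcal O)$.

Let $K$ be a global field of characteristic $p$. Call $\bar r:G_K\to H$ *geometrically surjective* if it is surjective on $G_{K\overline{\mathbb F}_p}$. A *marking* of a place $v$ where $\bar r$ is unramified is a decomposition
$$\bar r|_{G_{K_v}}=\bar\chi_{v,1}\oplus\dots\oplus\bar\chi_{v,m-n_v}\oplus\bar\rho_v,\qquad 1\le n_v=\dim\bar\rho_v<m,$$
in which no $\bar\chi_{v,j}$ is a Tate twist of a constituent of another summand. The trivial twist is included.

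**Definition 4.1.** A *Taylor–Wiles place of level $N\geq1$* is a marked place $w$ with $n_w=1$ and $q_w\equiv1\pmod{l^N}$. A *global datum* $(K,\bar r,S,a)$ consists of an everywhere unramified, geometrically surjective $\bar r:G_K\to H$, a finite set $S$ of marked places, and a Taylor–Wiles place $a\notin S$. We allow $S=\emptyset$.

Taylor–Wiles places of every level exist by the Chebotarev theorem and geometric surjectivity.

**Lemma 4.2.** *Let $\bar r:G_K\to H$ be geometrically surjective. Let $S_1,S_2$ be disjoint finite sets of places, and for $x\in S_2$ let $E_x/K_x$ be a finite Galois extension. There is a finite Galois extension $K'/K$, totally split at $S_1$, whose completions above each $x\in S_2$ contain $E_x$, and over which $\bar r$ remains geometrically surjective.*

*Proof.* Let $\tilde K$ be the compositum of the splitting field of $\bar r$ with the constant extension of degree $|H|$. Its Galois group is $H\times\mathbb Z/|H|$. Enlarge $S_1$ by places whose Frobenius elements meet every conjugacy class of this group.

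Weak approximation and Krasner's lemma give a separable polynomial whose splitting field $K'$ has the required local behaviour. The splitting at $S_1$ makes $K'$ linearly disjoint from $\tilde K$. If $H_0$ is the image of $G_{K'\overline{\mathbb F}_p}$, then $H/H_0\times\mathbb Z/|H|$ is a quotient of a procyclic group. Hence $H_0=H$. ∎

**Proposition 4.3.** *There is a global datum with $S=\{v_1,\dots,v_s\}$, $q_{v_i}=q_i$ and $\bar\rho_{v_i}(\mathrm{Frob}_{v_i})=\bar\Phi_i$.*

*Proof.* Choose a global field $K_0$ having distinct places $x_i$ with residue fields $\mathbb F_{q_i}$. For example, take an extension of $\mathbb F_p(t)$ of degree at least $s$ which is totally split at places of the required degrees.

Embed $H$ in a symmetric group $\mathfrak S_d$. By weak approximation, choose a separable polynomial of degree $d$ over $K_0$ whose splitting field $K_1$ is unramified at $x_i$, with Frobenius of the same cycle type as $h_i$. At three further places, require it to be a product of linear factors and one Eisenstein factor, of degrees $d$, $d-1$ and $2$ respectively. The geometric Galois group is then doubly transitive and contains a transposition, so it is $\mathfrak S_d$.

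Put $K=K_1^H$. The resulting map $G_K\to H$ is geometrically surjective. Choose a place of $K_1$ above $x_i$ with Frobenius $h_i$. Its restriction $v_i$ to $K$ has residue field $\mathbb F_{q_i}$. Apply Lemma 4.2 to remove all ramification while splitting the $v_i$. Mark a place above each $v_i$ using $h_i$, and choose $a$. ∎

### 4.2. Automorphic forms and Hecke operators

Fix any global datum, and put $S^+=S\cup\{a\}$. We use the notation $\mathsf G$, $\Gamma$, $R_0$ of Section 2 for the representations $(\bar\rho_v)_{v\in S}$. Let $Q$ be a finite, possibly empty, set of Taylor–Wiles places outside $S^+$.

Define $\mathcal K\subset\mathrm{GL}_m(\mathbb A_K)$ to be $\mathcal K_{n_v}$ at $v\in S^+\cup Q$ and $\mathrm{GL}_m(\mathfrak o_x)$ elsewhere. Put
$$X_Q=\mathrm{GL}_m(K)\mathbb A_K^\times\backslash\mathrm{GL}_m(\mathbb A_K)/\mathcal K.$$
Let $\Delta_Q$ be the Sylow $l$-subgroup of $\prod_{w\in Q}(k_w^\times)^{m-1}$, embedded in the first $m-1$ diagonal entries. Then $\mathsf G\times\Delta_Q$ acts on $X_Q$.

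Constant terms are averages over quotients of pro-$p$ groups, so cuspidality makes sense for functions valued in $\mathcal O$ or $\mathbb F$. By [Har74], the $\mathcal O$-valued cusp forms on $X_Q$ form a finite free submodule of the module $C_c(X_Q,\mathcal O)$ of finitely supported functions.

We use the following form of Lafforgue's theorem [Laf02, Théorème VI.9 and Corollaire VII.5]. Cuspidal automorphic representations $\pi$ of a general linear group over $K$ with central character of finite order correspond bijectively to irreducible, almost everywhere unramified, $l$-adic representations $r_\pi$ with determinant of finite order. The bijection is compatible with the local correspondence at every place. For $\mathrm{GL}_m$, the characteristic polynomial of geometric Frobenius at an unramified place $x$ is
$$\sum_i(-1)^iq_x^{-i(m-i)/2}\,T_{x,i}\,Y^{m-i}.\tag{2}$$

Consider the commutative $\mathcal O$-algebra generated by the $T_{x,i}$ for $x\notin S^+\cup Q$ and the $A_{v,t}$ for $v\in S^+\cup Q$. Let $\mathfrak n$ be the maximal ideal at which (2) is the characteristic polynomial for $\bar r$ and
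$$A_{v,t}=\delta(t)^{-1/2}\prod_j\bar\chi_{v,j}(t_j).$$
Here $\delta$ is the modulus character of the parabolic subgroup of type $(1^{m-n_v},n_v)$, and characters are transferred by class field theory. Let $\mathcal A_Q$ be the localisation at $\mathfrak n$ of the module of $\mathcal O$-valued cusp forms on $X_Q$.

**Proposition 4.4.** *The module $\mathcal A_Q$ is projective over $\mathcal O[\mathsf G\times\Delta_Q]$.*

*Proof.* Let $\tilde{\mathcal K}\supset\mathcal K$ be the compact subgroup with quotient $\mathsf G\times\Delta_Q$. Every scalar in $\tilde{\mathcal K}$ lies in $\mathcal K$. The stabiliser of the class of $g$ is therefore a quotient of the finite group $\mathrm{PGL}_m(K)\cap g\tilde{\mathcal K}g^{-1}$. This is a $p$-group, because the component of $\tilde{\mathcal K}$ at $a$ is pro-$p$. Hence $C_c(X_Q,\mathcal O)$ is projective.

To show that $\mathcal A_Q$ is a direct summand, we construct an operator killing the Eisenstein spectrum, in the spirit of [LV07]. By the spectral decomposition [MW95], the unramified Hecke eigenvalues on the orthogonal complement of the cusp forms in $L^2(X_Q)$ lie in finitely many families
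$$r_{\pi_1}z_1^{\deg}\oplus\dots\oplus r_{\pi_e}z_e^{\deg},\qquad e\ge2.$$
Here the $\pi_i$ are cuspidal with central characters of finite order, and the $z_i$ are variables.

Each family defines a homomorphism from the unramified Hecke algebra of $\mathrm{GL}_m$ to $\mathcal O'[z_1^{\pm1},\dots,z_e^{\pm1}]$, for a finite extension $\mathcal O'$ of $\mathcal O$. The target is integral over the image, since a unit multiple of $z_i^{\deg x}$ is a root of (2), whose constant term is invertible. If the kernel were contained in $\mathfrak n$, lying over would produce a reducible representation in characteristic $l$ with the same Frobenius polynomials as $\bar r$. This contradicts absolute irreducibility.

Multiplying one element from each kernel gives an unramified Hecke operator $T\notin\mathfrak n$ that maps $C_c(X_Q,\mathcal O)$ into the cusp forms. If $e_{\mathfrak n}$ is the projection from cusp forms to $\mathcal A_Q$, then $T^{-1}e_{\mathfrak n}T$ is an equivariant retraction onto $\mathcal A_Q$. ∎

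### 4.3. Multiplicity one

Put $\mathcal P_Q=\operatorname{Hom}_{\mathcal O}(\mathcal A_Q,\mathcal O)$. For a finite $\mathcal O[\mathsf G]$-module $\sigma$, define
$$M_Q(\sigma)=\mathcal P_Q\otimes_{\mathcal O[\mathsf G]}\sigma.$$

**Theorem 4.5.** *We have $\dim_{\mathbb F}M_Q(\Gamma)/\mathfrak n\le1$.*

*Proof.* The dual of this space embeds in the $\mathbb F$-valued cusp forms $f$ on $X_Q$ which are killed by $\mathfrak n$ and transform by the chosen nondegenerate character under the unitriangular subgroup of $\mathsf G$.

Choose a nondegenerate character $\Theta$ of $U(K)\backslash U(\mathbb A_K)$. We have the Whittaker expansion
$$W_f(g)=\int_{U(K)\backslash U(\mathbb A_K)}f(ug)\Theta(u)^{-1}du,\qquad f(g)=\sum_{\gamma\in U(K)\backslash P_m(K)}W_f(\gamma g).\tag{3}$$
Its usual proof [Sha74] uses only cuspidality and Fourier inversion for locally constant functions on the compact groups $(K\backslash\mathbb A_K)^j$. These groups have exponent $p$, so the proof is valid over $\mathbb F$.

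Choose a diagonal $g_0\in P_m(\mathbb A_K)$ such that $u\mapsto\Theta(g_0ug_0^{-1})$ is $1$-adapted outside $S$, and is $n_v$-adapted and induces the chosen character at each $v\in S$. We claim that $f\mapsto W_f(g_0)$ is injective.

Suppose that $W_f(g_0)=0$, and write $\Omega=S^+\cup Q$. Apply Lemma 3.1 outside $\Omega$ and Proposition 3.2 at $\Omega$ to the function $g\mapsto W_f(g_0g)$, changing one coordinate at a time. Modulo $\mathcal K$, any given $g$ has only finitely many nontrivial coordinates. It follows that $W_f$ vanishes on
$$\prod_{v\in\Omega}P_m(K_v)\times\mathrm{GL}_m(\mathbb A_K^\Omega).$$
By (3), so does $f$. By weak approximation this set surjects onto $X_Q$. Hence $f=0$. ∎

## 5. Galois representations and deformation rings

### 5.1. Local deformation rings

Let $v$ be a marked place. For two different summands of the marking, the module of linear maps between them has $H^0=H^2=0$, by the definition and local duality. The Euler characteristic formula gives $H^1=0$. Every lift therefore decomposes uniquely as
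$$\chi_{v,1}\oplus\dots\oplus\chi_{v,m-n_v}\oplus\rho_v.\tag{4}$$

Let $R_v$ be the ring of lifts of $\bar r|_{G_{K_v}}$ with trivial determinant. The determinant condition determines $\chi_{v,1}$. So $R_v$ is a power series ring over the completed tensor product of the lifting rings of $\bar\rho_v$ and of the $\bar\chi_{v,j}$ with $j\geq2$. It has dimension $m^2$. The lifting ring of a character is a power series ring over the group ring of the Sylow $l$-subgroup of $k_v^\times$.

Put
$$R^{\rm loc}=\widehat\bigotimes_{v\in S^+}R_v,\qquad d=(m^2-1)|S^+|.$$
By Section 2, $R^{\rm loc}$ is a reduced $\mathcal O$-flat complete intersection of dimension $1+d$. It is flat over $R_0$. If $S=\emptyset$, then $\operatorname{Spec}R^{\rm loc}/\lambda$ is irreducible.

### 5.2. Local-global compatibility

Let $R_Q$ be the universal ring for deformations of $\bar r$ with trivial determinant which are unramified outside $S^+\cup Q$. It is topologically generated by traces. The characters $\chi_{w,j}$ make it an $\mathcal O[\Delta_Q]$-algebra.

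**Proposition 5.1.** *There is a decomposition*
$$\mathcal A_Q\otimes\bar L=\bigoplus_r\ \bigotimes_{v\in S}\pi(\rho_v)^{(1)}.\tag{5}$$
*Here $r$ runs over the continuous $\bar L$-points of $R_Q$, the representation $\rho_v$ is defined by (4), and $\pi(\rho_v)$ is its local Langlands correspondent, which is generic. The ring $R_Q$ surjects onto the Hecke algebra of $\mathcal A_Q$, compatibly with $\Delta_Q$.*

*Proof.* By Lafforgue's theorem, these points $r$ correspond exactly to the cuspidal $\pi$ with trivial central character, unramified outside $S^+\cup Q$, whose unramified eigenvalues reduce to those of $\bar r$. Each such $\pi$ is generic and occurs once in the cusp forms [Sha74].

At $v\in S^+\cup Q$, local-global compatibility gives
$$\pi_v=\chi_{v,1}\times\dots\times\chi_{v,m-n_v}\times\pi(\rho_v).$$
This normalised induction is irreducible, because the marking prevents segments in different factors from being linked. As $\pi_v$ is generic, so is $\pi(\rho_v)$.

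By Casselman's canonical lifting [Cas, §4.1], the part of $\pi_v^{\mathcal K_{n_v}}$ on which all the $A_t$ are invertible is isomorphic to the first congruence invariants of the normalised Jacquet module along $V$. Under this isomorphism $A_t$ becomes $\delta(t)^{-1/2}t$.

By the geometric lemma [BZ77], the characters of $D$ in this Jacquet module are tuples drawn from the cuspidal support of $\pi_v$. By the marking, only $(\chi_{v,j})_j$ reduces to $(\bar\chi_{v,j})_j$, and its generalised eigenspace is $\bigotimes_j\chi_{v,j}\otimes\pi(\rho_v)$. So the contribution of $v$ after localisation is $\pi(\rho_v)^{(1)}$, with
$$A_{v,t}=\delta(t)^{-1/2}\prod_j\chi_{v,j}(t_j).$$
When $n_v=1$ this contribution is a line. This proves (5).

The Hecke algebra is thus a closed subring of $\prod_r\bar L$. It contains the image of $R_Q$, which is topologically generated by traces of Frobenius elements. Conversely, that image contains the $T_{x,i}$ by (2), and the $A_{v,t}$ by the formula above. The action of $\Delta_Q$ is the case where the $t_j$ are units. ∎

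**Corollary 5.2.**

1. *The $R_Q$-module $M_Q(\Gamma)$ is cyclic, and every continuous $\bar L$-point of $R_Q$ lies in its support.*
2. *The module $\mathcal P_Q$ is free over $\mathcal O[\Delta_Q]$, of positive rank independent of $Q$.*
3. *The idempotent $\varepsilon_{\mathcal T}$ acts as $1$ on $M_Q(\Gamma_{\mathcal T})[1/l]$ and as $0$ on $M_Q(\Gamma^{\mathcal T})[1/l]$.*

*Proof.* Part 1 follows from Theorem 4.5, Proposition 5.1 and (G2).

Freeness follows from Proposition 4.4, and the rank is the $\mathcal O$-rank of $\mathcal A_Q^{\Delta_Q}$. Taking these invariants in (5) retains exactly the $r$ unramified at $Q$. So the rank is that of $\mathcal A_\emptyset$. It is positive because $H$ lifts to $\mathrm{SL}_m(\mathcal O)$.

Finally, $\varepsilon_{\mathcal T}$ is a polynomial in traces of inertia on the $\rho_v$, so it defines an element of $R_Q[1/l]$. Part 3 then follows from (5), (G1) and (G2). ∎

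### 5.3. Global deformation rings

Let $R_Q^\square\cong R_Q[[z_1,\dots,z_d]]$ be the ring with $\mathrm{SL}_m$-framings at $S^+$. We choose these isomorphisms compatibly with the surjections $R_Q^\square\to R_\emptyset^\square$. Let $\mathfrak g=\mathfrak{sl}_m(\mathbb F)$, with the adjoint action of $\bar r$. Since $l\nmid m$, this module is self-dual and $\mathfrak g^H=0$. Put
$$\mathrm{Sel}_Q=\ker\Big(H^1(G_{K,S^+},\mathfrak g(1))\to\bigoplus_{w\in Q}H^1(K_w,\mathfrak g(1))\Big),\qquad h=\dim\mathrm{Sel}_\emptyset.$$

**Lemma 5.3.** *Let $g_Q=\dim\mathrm{Sel}_Q+(m-1)|Q|$. There is a presentation*
$$R_Q^\square\cong R^{\rm loc}[[x_1,\dots,x_{g_Q}]]/(f_1,\dots,f_{g_Q}).$$

*Proof.* Let $\mathcal C$ be the mapping fibre of
$$R\Gamma(G_{K,S^+\cup Q},\mathfrak g)\to\bigoplus_{v\in S^+}R\Gamma(K_v,\mathfrak g).$$
Relative obstruction theory gives a presentation with $h^1(\mathcal C)$ variables and at most $h^2(\mathcal C)$ relations; see [Kis07, §4.1].

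Over a function field of characteristic different from $l$, the local and global Euler characteristics vanish. Also $H^0(\mathcal C)=0$, and $H^3(\mathcal C)=0$ by Poitou–Tate duality and $\mathfrak g^H=0$. Hence $h^1(\mathcal C)=h^2(\mathcal C)$. The same duality gives an exact sequence
$$0\to\bigoplus_{w\in Q}H^0(K_w,\mathfrak g(1))\to H^2(\mathcal C)^\vee\to\mathrm{Sel}_Q\to0.$$
Each summand on the left has dimension $m-1$. ∎

**Lemma 5.4.** *For each $N\geq1$ there is a set $Q_N$ of $h$ Taylor–Wiles places of level $N$, disjoint from $S^+$, with $\mathrm{Sel}_{Q_N}=0$.*

*Proof.* First, every nonzero $H$-submodule $\mathfrak w\subset\mathfrak g$ has a nonzero vector fixed by some $\eta\in H$ with $m$ distinct eigenvalues in $\mathbb F$. If $\mathfrak w$ contains a nonzero diagonal matrix, take $\eta\in C$. Otherwise its decomposition under $C$ shows that it contains an elementary matrix $E_{ij}$. Then $\sum_{e=0}^{m-1}c^eE_{ij}c^{-e}$ is nonzero and fixed by $\eta=c$. Since $\eta$ is semisimple, in both cases $\mathfrak w\not\subset(\eta-1)\mathfrak g$.

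Let $\xi$ be a cocycle representing a nonzero class in $H^1(G_{K,S^+},\mathfrak g(1))$. Let $K_N$ be the compositum of $K(\zeta_{l^N})$ and the splitting field of $\bar r$. Geometric surjectivity gives $\operatorname{Gal}(K_N/K(\zeta_{l^N}))=H$. As $l\nmid|H|$ and $\mathfrak g^H=0$, we have $H^1(\operatorname{Gal}(K_N/K),\mathfrak g(1))=0$. So $\xi(G_{K_N})$ spans a nonzero submodule $\mathfrak w$.

Choose $\eta$ as above, and a lift $\gamma_0\in G_{K(\zeta_{l^N})}$. For some $\gamma\in G_{K_N}$,
$$\xi(\gamma\gamma_0)=\xi(\gamma)+\xi(\gamma_0)\notin(\eta-1)\mathfrak g.$$
The Chebotarev theorem gives a Taylor–Wiles place of level $N$ at which the class of $\xi$ is nonzero. Repeat this until the Selmer group vanishes, and add further places if fewer than $h$ have been used. ∎

### 5.4. Patching

Put $g=(m-1)h$ and
$$R_\infty=R^{\rm loc}[[x_1,\dots,x_g]],\qquad S_\infty=\mathcal O[[y_1,\dots,y_g,z_1,\dots,z_d]].$$
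Both rings have dimension $1+d+g$. Write $\mathfrak m_S$ for the maximal ideal of $S_\infty$.

**Proposition 5.5.** *There exist a local homomorphism $\iota:S_\infty\to R_\infty$, a surjection of $R^{\rm loc}$-algebras $\varphi:R_\infty\to R_\emptyset^\square$, and an exact $\mathcal O$-linear functor $M$ from finite $\mathcal O[\mathsf G]$-modules to finite $R_\infty$-modules, with the following properties.*

1. *We have $\varphi\iota(y_i)=0$ and $\varphi\iota(z_i)=z_i$.*
2. *If $\sigma$ is $\mathcal O$-free, then $M(\sigma)$ is finite free over $S_\infty$. If $\lambda\sigma=0$, then $M(\sigma)$ is finite free over $S_\infty/\lambda$.*
3. *We have $M(\Gamma)\cong R_\infty/I$ for a proper ideal $I$, and $\varphi(I)$ vanishes at every continuous $\bar L$-point of $R_\emptyset^\square$.*
4. *The idempotent $\varepsilon_{\mathcal T}$ acts as $1$ on $M(\Gamma_{\mathcal T})[1/l]$ and as $0$ on $M(\Gamma^{\mathcal T})[1/l]$.*

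*Proof.* Lemmas 5.3 and 5.4 give surjections $R_\infty\to R_{Q_N}^\square$. Let $\varphi_N$ be the composite to $R_\emptyset^\square$. Send the elements $1+y_i$ to generators of the $g$ cyclic factors of $\Delta_{Q_N}$, and lift the resulting map $S_\infty\to R^\square_{Q_N}$ to $\iota_N:S_\infty\to R_\infty$.

Put $\mathcal P_N=\mathcal P_{Q_N}[[z_1,\dots,z_d]]$. For fixed $e$ and large $N$, the module $\mathcal P_N/\mathfrak m_S^e$ is free over $S_\infty/\mathfrak m_S^e$, of rank independent of $N$. After choosing bases, there are only finitely many possibilities for the action of $R_\infty[\mathsf G]$ on it. Passing to a diagonal subsequence, we may assume that these actions stabilise for every $e$, and that $\iota_N$ and $\varphi_N$ converge to maps $\iota$ and $\varphi$. The map $\varphi$ is surjective because it is surjective on cotangent spaces.

In the limit we obtain an $R_\infty[\mathsf G]$-module $\mathcal P_\infty$ which is finite free over $S_\infty$ via $\iota$. It satisfies $\mathcal P_\infty/\mathfrak m_S^e\cong\mathcal P_N/\mathfrak m_S^e$ for large $N$ in the subsequence. Its reduction modulo $\mathfrak m_S$ is projective over $\mathbb F[\mathsf G]$ by Proposition 4.4, so it is projective over $S_\infty[\mathsf G]$. Define $M(\sigma)=\mathcal P_\infty\otimes_{\mathcal O[\mathsf G]}\sigma$. Exactness and properties 1 and 2 follow.

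Cyclicity of $M(\Gamma)$ can be checked modulo $\mathfrak m_S$, where it follows from Corollary 5.2(1). Write $M_{Q_N}(\Gamma)[[z]]=R_\infty/I_N$, and let $x$ be a point of $R_\emptyset^\square$ valued in the integers $\mathcal O'$ of a finite extension of $L$. The same corollary gives $x\varphi_N(I_N)=0$. If $f\in I$, then $f\in I_N+\iota_N(\mathfrak m_S)^eR_\infty$ for large $N$. Hence $x\varphi(f)\in\mathfrak m_{\mathcal O'}^e$ for all $e$, so $x\varphi(f)=0$. Such a point $x$ exists, so $I$ is proper.

Finally, choose $e$ with $l^e\varepsilon_{\mathcal T}\in R_0$. By Corollary 5.2(3), this element acts as $l^e$ and $0$ on the two torsion-free modules at every finite level. These identities pass to the limit. ∎

To prove $I=0$ we need the following instance of de Jong's conjecture [dJ01]. We give a proof, which covers $l=2$.

**Lemma 5.6.** *For every global datum, $R_\emptyset$ is finite over $\mathcal O$.*

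*Proof.* Suppose first that $S=\emptyset$. Then $\operatorname{Spec}R_\infty/\lambda$ is irreducible. Its closed subscheme defined by $I$ is finite free and nonzero over $S_\infty/\lambda$, so has full dimension. Hence $I$ is nilpotent modulo $\lambda$, and $R_\infty/\mathfrak m_SR_\infty$ is Artinian. By Proposition 5.5(1), this ring surjects onto $R_\emptyset/\lambda$. This proves the lemma in this case.

In general, let $B$ be a quotient domain of $R_\emptyset/\lambda$, with deformation $r:G_K\to\mathrm{SL}_m(B)$. At $v\in S^+$, the image of inertia is topologically generated by a matrix $\Sigma$ which is residually trivial and conjugate to $\Sigma^{q_v}$. Its eigenvalues are roots of unity reducing to $1$, and so equal $1$ in characteristic $l$. Thus $\Sigma$ is unipotent and has finite order.

By Lemma 4.2, $r$ becomes everywhere unramified over a finite extension $K'$ over which $\bar r$ is still geometrically surjective. Apply the first case to a datum $(K',\bar r,\emptyset,a')$. Since $B$ is a domain of characteristic $l$, the classifying map of $r|_{G_{K'}}$ factors through $\mathbb F$. So $r$ has finite image.

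The traces of $r$ are therefore algebraic over $\mathbb F$, and hence lie in $\mathbb F$. They generate $B$ topologically, so $B=\mathbb F$. Thus $R_\emptyset/\lambda$ is Artinian. ∎

**Theorem 5.7.** *The module $M(\Gamma)$ is free of rank one over $R_\infty$. Under an isomorphism $M(\Gamma)\cong R_\infty$, the functor $M$ takes (1) to*
$$0\to J_{\mathcal T}R_\infty\to R_\infty\to R_\infty/J_{\mathcal T}R_\infty\to0.$$

*Proof.* The module $R_\infty/I$ is finite free over $S_\infty$, hence maximal Cohen–Macaulay over $R_\infty$. Its support is therefore a union of irreducible components. These components correspond to minimal primes $\mathfrak q$ of $R^{\rm loc}$. We show that every $\mathfrak q$ occurs, using the lifting argument of Khare and Wintenberger [KW09].

By Lemma 5.3, $R_\emptyset^\square/\mathfrak qR_\emptyset^\square$ has dimension at least $1+d$. By Lemma 5.6, $R_\emptyset^\square/\lambda$ has dimension $d$. So there is a characteristic zero point $x$ of $R_\emptyset^\square$ whose image lies on $V(\mathfrak q)$.

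The corresponding representation $r$ comes from a cuspidal automorphic representation, whose local components are generic. Hence $\operatorname{Hom}_{G_{K_v}}(r,r(1))=0$ for all $v$; this is the usual reformulation of the absence of linked segments, as in [BLGGT14, Lemma 1.3.2]. By local duality, the local lifting problems at $r$ are unobstructed. So the image of $x$ is a regular point of $R^{\rm loc}[1/l]$, and lies on no other component.

Proposition 5.5(3) puts $x\varphi$ in the support of $R_\infty/I$. That support therefore contains the component belonging to $\mathfrak q$. As $R_\infty$ is reduced, $I=0$.

Now $M(\Gamma^{\mathcal T})$ is an ideal of $R_\infty$ killed by $\varepsilon_{\mathcal T}$. The quotient $M(\Gamma_{\mathcal T})$ is $\mathcal O$-flat, and $\varepsilon_{\mathcal T}$ acts as $1$ on its generic fibre. So this ideal is exactly the annihilator of $\varepsilon_{\mathcal T}$ in $R_\infty$. By flatness over $R_0$, that annihilator is $J_{\mathcal T}R_\infty$. ∎

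*Proof of Theorem 1.2.* By Proposition 2.1 we may work with $R_0$. Choose the global datum of Proposition 4.3. The map $R_0\to R_\infty$ is flat and local. The Cohen–Macaulay and Gorenstein properties descend along it and along its base changes, and it preserves codimension. So it suffices to prove the corresponding assertions over $R_\infty$.

For part 1, the ring $R_\infty/J_{\mathcal T}R_\infty=M(\Gamma_{\mathcal T})$ is finite free over the regular ring $S_\infty$. It is therefore zero or Cohen–Macaulay of full dimension.

For part 2, exactness gives
$$R_\infty\Big/\sum_iJ_{\mathcal T_i}R_\infty=M\Big(\Gamma\Big/\sum_i\Gamma^{\mathcal T_i}\Big).$$
Since the $\mathcal T_i$ have empty intersection, (G1) shows that $\Gamma/\sum_i\Gamma^{\mathcal T_i}$ has finite length. The right side thus has a finite filtration by free $S_\infty/\lambda$-modules. It is zero or Cohen–Macaulay of codimension one.

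For part 3, let $\tau^c$ be the set of the other types of lifts. As $R_\infty$ is Gorenstein, the canonical module of $R_\infty/J_\tau R_\infty$ is the annihilator of $J_\tau R_\infty$, namely $J_{\tau^c}R_\infty$. This is the largest ideal on which $\varepsilon_\tau$ acts as $1$.

The submodule $M(\Gamma\cap\sigma_\tau)\subset R_\infty$ has $\mathcal O$-flat cokernel and generic fibre $\varepsilon_\tau R_\infty[1/l]$, so it is the same ideal. By (G3), the lattices $\Gamma\cap\sigma_\tau$ and $\Gamma_\tau$ in $\sigma_\tau$ are homothetic. The canonical module is therefore isomorphic to $M(\Gamma_\tau)=R_\infty/J_\tau R_\infty$. ∎

*Proof of Corollary 1.3.* We may assume $R\ne0$. A completed tensor product of $\mathcal O$-flat Cohen–Macaulay rings is Cohen–Macaulay, so Theorem 1.2 shows that $B$ is. We have
$$\dim\Lambda\le\dim B-c\le\dim R\le\dim\Lambda.$$
Hence the $f_i$ form a regular sequence, and $R$ is Cohen–Macaulay of dimension $\dim\Lambda$. It is free over $\Lambda$ by the Auslander–Buchsbaum formula. In particular it has no $l$-torsion, which gives the last assertion. ∎

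**Remark.** Two natural questions are not settled here. The Gelfand–Graev representation does not distinguish between monodromy operators, so the proof says nothing about the normalisations of the separate components within one type. The proof is also specific to $\mathrm{GL}_n$: it depends on the expansion (3), and for other groups cusp forms need not be generic.
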